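\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\uO}{\underline{\Omega}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\et}{\textrm{\'et}}
\newcommand{\stmt}[2]{\vskip3mm\noindent\textbf{#1}. {\itshape #2}\vskip3mm}
\newcommand{\pf}{\noindent\textit{Proof}. }
\newcommand{\para}[1]{\vskip3mm\textbf{#1}}

\begin{document}

\begin{center}
\textbf{Integral $p$-adic cohomology with compact supports:\\
finiteness, and links with \'etale and rigid cohomology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip8mm
\noindent\textbf{Contents}
\begin{enumerate}
\item[] Introduction
\item[1.] Ruled valuations
\item[2.] Integral cohomology with compact supports
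\item[3.] Comparison with \'etale cohomology and rigid cohomology
\end{enumerate}

\noindent\textbf{R\'esum\'e}

Soit $k$ un corps parfait de caract\'eristique $p$. Nous montrons que la cohomologie cdh \`a supports compacts du complexe de de Rham--Witt d'un $k$-sch\'ema s\'epar\'e de type fini de dimension $d$ est de type fini sur $W(k)$ si $p>(d+3)\,d!$ ou si $d\leqslant3$. Elle redonne la cohomologie rigide apr\`es inversion de $p$ et, sur un corps alg\'ebriquement clos, la cohomologie \'etale \`a coefficients dans $\ZZ_p$ par passage aux invariants sous Frobenius.

\vskip4mm
\noindent\textbf{Abstract}

Let $k$ be a perfect field of characteristic $p$ and $X$ a separated $k$-scheme of finite type of dimension $d$, with arbitrary singularities and not necessarily proper. We prove that the compactly supported cdh cohomology of the de Rham--Witt complex of $X$ is finitely generated over $W(k)$ if $p>(d+3)\,d!$ or $d\leqslant3$. It becomes rigid cohomology after inverting $p$. If $k$ is algebraically closed, its Frobenius invariants are \'etale cohomology with coefficients in $\ZZ_p$, torsion included. For the remaining primes we deduce the same statements from a property of valuations which is implied by local uniformization.

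\vskip4mm
Keywords: integral $p$-adic cohomology, de Rham--Witt complex, cdh topology, valuations, rigid cohomology, \'etale cohomology.

\section*{Introduction}

Compactly supported $p$-adic \'etale cohomology can be cut out of rigid cohomology by the equation $\phi=1$ [Et, theo (3.3.13)]. This is a statement about vector spaces. An integral version calls for a finitely generated cohomology over $W=W(k)$ which extends crystalline cohomology to open and singular varieties.

Crystalline cohomology itself is not finitely generated for such varieties, and neither is overconvergent de Rham--Witt cohomology [E-S]. Ertl, Shiho and Sprang construct a finitely generated theory, without supports, under four hypotheses of resolution and factorization which are known together only in dimension $\leqslant2$ [E-S-S]. Without these hypotheses they treat degrees $\leqslant1$. Merici weakens some of the hypotheses [Me], and Merici, R\"ulling and Saito define a tame candidate unconditionally [M-R-S]. Here we prove the following.

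\stmt{Theorem}{There are complexes $R\Gamma_c(X/W)$ with a Frobenius $\phi$, defined for separated $k$-schemes $X$ of finite type, contravariant for proper maps, with localization triangles, and equal to crystalline cohomology for $X$ smooth and proper. Suppose $\dim X\leqslant d$, and either $d\leqslant 3$ or $p>(d+3)\,d!$. Then:
\begin{enumerate}
\item[(1)] $R\Gamma_c(X/W)$ is a perfect complex of $W$-modules;
\item[(2)] $R\Gamma_c(X/W)\otimes\QQ\simeq R\Gamma_{\mathrm{rig},c}(X)$;
\item[(3)] if $k$ is algebraically closed, there are exact sequences
$$0\to H^i_{\et,c}(X,\ZZ_p)\to H^i_c(X/W)\xrightarrow{1-\phi}H^i_c(X/W)\to0.$$
\end{enumerate}}

In \S1 we introduce a condition $(R_d)$: up to strict henselization, every nontrivially valued function field of dimension $\leqslant d$ is ruled. The condition asks for no regular model and involves no boundary divisor. We prove it for $p>(d+3)\,d!$ [theo (1.2)]. The proof combines Albanese's method of projections, in Artin's version [Ab], with Jung's method. Projections in large characteristic for which both the cover and its branch divisor have local degree $<p$ also appear in [JS], and no novelty is claimed for that strategy.

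The main new step is in \S2. It is a d\'evissage which uses $(R_d)$ where one would normally use resolution of singularities [prop (2.3)]. It shows that the cdh cohomology sheaves of differential forms are coherent [theo (2.4)], and finiteness follows [theo (2.6)]. The smooth case [prop (2.1)] is derived from the work of Elmanto and Morrow on syntomic and motivic cohomology [E-M]; in degree $0$ it is due to Huber, Kebekus and Kelly [H-K-K].

In \S3 we compare with \'etale cohomology [prop (3.1)] and, by the same d\'evissage, with rigid cohomology [theo (3.2)].

The problem is not settled here for all primes. When $d\geqslant4$ and $p\leqslant(d+3)\,d!$, assertions (1)--(3) are proved only under the hypothesis $(R_d)$.

\section*{1. Ruled valuations}

\textbf{1.1.} Throughout, $k$ is a perfect field of characteristic $p>0$. Function fields are finitely generated over $k$, and valuations are trivial on $k$. The strict henselization of a valued field $K$ is written $K^{\sh}$.

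A valuation $v$ of a function field $K$ is \textit{ruled} if there exist a function field $K_1$, a valuation of the rational function field $K_1(z)$ whose residue field is algebraic over that of $K_1$, and a $k$-isomorphism of valued fields $K^{\sh}\simeq K_1(z)^{\sh}$. We consider the condition

\vskip2mm
\noindent$(R_d)$\quad\textit{Every nontrivial valuation of a function field of transcendence degree $\leqslant d$ is ruled.}
\vskip2mm

Local uniformization implies ruledness. Indeed, suppose that $v$ is centred at a regular point $y$ of a model, and that its residue field is algebraic over $k(y)$. Let $u$ lift a separating transcendence basis of $k(y)$, and let $x_1,\dots,x_c$ be regular parameters. Then $K^{\sh}=k(u,x)^{\sh}$, and we take $K_1=k(u,x_1,\dots,x_{c-1})$. In particular divisorial valuations are ruled, and $(R_3)$ holds for every $p$ by the resolution of threefolds [C-P].

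\stmt{Theorem (1.2)}{If $p>(d+3)\,d!$, then $(R_d)$ holds.}

We may assume $k$ algebraically closed, since this does not change strict henselizations. Let $K$ have transcendence degree $n\leqslant d$, and let $s$ be the transcendence degree of the residue field of $v$. If $s=n-1$, then $v$ is divisorial. So we assume $s\leqslant n-2$. Compose $v$ with a valuation of its residue field to obtain a valuation $\hat v$ with residue field $k$.

\stmt{Lemma (1.3)}{Let $y$ be the centre of $\hat v$ on a normal model $Y$ of $K$, and $x_1,\dots,x_n$ a system of parameters at $y$. Let $O_1\subset O_0\subset O$ be the henselizations of $k[x_1,\dots,x_{n-1}]$, $k[x_1,\dots,x_n]$ and $\cO_Y$ at the centres of $\hat v$. Suppose that:
\begin{enumerate}
\item[(a)] $O$ has rank $<p$ over $O_0$;
\item[(b)] $O[1/\Delta]$ is \'etale over $O_0[1/\Delta]$, where $\Delta\in O_1[x_n]$ is a product of monic polynomials of degree $<p$;
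\item[(c)] the residue field of $v$ is algebraic over that of $K_1=k(x_1,\dots,x_{n-1})$.
\end{enumerate}
Then $v$ is ruled.}

\pf Put $z=x_n$ and $K_0=K_1(z)$. Extend $\hat v$, hence $v$, to an algebraic closure of $K$, and embed $O$ in the valuation ring of $\hat v$ by a local map. From now on only $v$ is used. The rings $O_1$, $O_0$, $O$ lie in $K_1^{\sh}$, $K_0^{\sh}$, $K^{\sh}$. By (a), $[K^{\sh}:K_0^{\sh}]<p$.

An extension of degree $<p$ of a strictly henselian field is totally tamely ramified. So the roots $\theta_i$ of $\Delta$ lie in the maximal tame extension $K_1^t$ of $K_1^{\sh}$. We may suppose $\Delta\neq1$. There are two cases.

\textit{Case A: for some root $\theta$, $v(z-\theta)$ is not in the value group of $\overline K_1$.} Adjoin to $K_1^t(z)$ all roots of $z-\theta$ of order prime to $p$. The value group of the resulting field is divisible by all primes other than $p$. Hence its strict henselization contains $K$.

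\textit{Case B: all $v(z-\theta_i)$ are in the value group of $\overline K_1$.} Choose a root $\theta$ with $v(z-\theta)$ maximal. Write $z=\theta+rZ$, with $r\in\overline K_1$ and $v(Z)=0$. Let $\overline V_1$ be the valuation ring of $\overline K_1$, and $S$ the strict henselization of $\overline V_1[Z]$ at the centre of $v$. The ring $S$ contains $O_0$, since $O_0$ is ind-\'etale over $k[x]$. By the choice of $\theta$, each $z-\theta_i$ is an element of $\overline K_1^{\times}$ times a unit of $S$.

Thus $O$ induces a finite \'etale cover of degree $<p$ of $S\otimes_{\overline V_1}\overline K_1$. This cover splits, because smooth morphisms are locally $1$-aspherical for the primes different from $p$ [SGA 4, XV, 2.1]. Therefore $K\subset\overline K_1(z)^{\sh}$. This field is a union of extensions of $p$-power degree of $K_1^t(z)^{\sh}$, so $K\subset K_1^t(z)^{\sh}$.

\vskip2mm
Let $G$ be the absolute Galois group of $K_0^{\sh}$. In case A, for $\sigma\in G$, we have $v(z-\sigma\theta)=v(z-\theta)$. This value is not that of an element of $\overline K_1$, so $v(\theta-\sigma\theta)>v(z-\theta)$. We may therefore replace $\theta$ by the mean of its $G$-conjugates, whose number is $<p$; the argument of case A is unaffected.

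In both cases we have now obtained
$$K\subset K_0^{\sh}\cdot K_1'(w),$$
where $K_1'/K_1^{\sh}$ is finite Galois, and $w$ is either $z$ or a root of $z-\theta$ of order prime to $p$. The group $G$ preserves $K_1'$ and multiplies $w$ by roots of unity.

Let $H\subset G$ be the subgroup fixing $K$. The elements of $H$ acting trivially on $K_1'$ have a fixed field of the form $K_1'(w^m)$ in $K_1'(w)$. By Hilbert's theorem 90, some $w'=aw^m$ with $a\in K_1'^{\times}$ is fixed by $H$. Hence $K_1'(w)^H=K_2(w')$, where $K_2=K_1'^H$. Galois theory gives
$$K^{\sh}=K_0^{\sh}\cdot K_2(w')=K_2(w')^{\sh}.$$
Finally $K_2$ is the strict henselization of a finite extension of $K_1$, and (c) gives the condition on residue fields. $\square$

\para{1.4.} We shall find the data of (1.3) by projecting repeatedly from the centre of $\hat v$. Let $X$ be a normal projective model of $K$, and $E$ a nonzero space of sections of a line bundle on $X$. Let $Z\subset\PP(E)$ be the image of the associated rational map. We call $E$ \textit{big} if $\dim Z=n$, and then write $Y$ for the normalization of $Z$ in $K$. We call a big $E$ \textit{separable} if $K/k(Z)$ is separable.

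Intersection numbers are computed on a sufficiently high normal projective model $T$ of $K$. Let $L$ be the pullback of $\cO_Z(1)$ to $T$. If $E$ is separable, the Jacobians
$$s_0^{\,n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0),\qquad s_i\in E,$$
generate a line bundle $M$ on $T$. It is the image of $\Omega^n_Z(n+1)$ in the sheaf of rational twisted $n$-forms. Call a prime divisor $G$ of $Y$ \textit{fixed} if $Y\to Z$ is ramified at its generic point. Put
$$P=M\cdot L^{n-1},\qquad \beta=\sum_{G\ \mathrm{fixed}}G\cdot L^{n-1}.$$
If $E$ is not big, or not separable, put $P=\beta=0$. In all cases set
$$\Phi(E)=P+\beta+2L^n\geqslant0.$$

Let $\zeta\in Z$ be the centre of $\hat v$, and $E'\subset E$ the hyperplane of sections vanishing at $\zeta$.

\stmt{Lemma (1.4.1)}{Let $E$ be big. Then $\Phi(E)\geqslant\Phi(E')$. If $\Phi(E)-\Phi(E')<p$ and the centre of $v$ on $Z$ has dimension $s$, then $v$ is ruled.}

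\pf Use primes for the objects attached to $E'$. We have $L'=L-F$, where $\mathfrak m_\zeta\cO_T=\cO_T(-F)$. The multiplicities of $\mathfrak m_\zeta$ on $Y$, and on a prime divisor $G$ of $Y$, are
$$e=L^n-L'^n=F\cdot L'^{n-1},\qquad e(G)=G\cdot(L^{n-1}-L'^{n-1}),$$
where $G$ is identified with its strict transform. If $E$ is not separable, then $e$ is a positive multiple of $p$ and $\Phi(E)-\Phi(E')=2e$, so there is nothing more to prove. Assume that $E$ is separable.

Choose $s_0\in E\setminus E'$ and general $s_1,\dots,s_n\in E'$, and put $x_i=s_i/s_0$. The $x_i$ generate a reduction of $\mathfrak m_\zeta$. The differentials of $E'/s_0$ generate $\Omega^1_Z$ at $\zeta$. So the Jacobian $J$ of $s_0,\dots,s_n$, viewed as a section of $M$, vanishes on no component of $F$.

Call a prime divisor of $Y$ \textit{moving} if $J$ vanishes on it as a section of $M$. Let $\mu_1$ and $\mu_2$ be the sums of the $e(G)$ over the moving and the fixed divisors respectively. A divisor of $T$ which is exceptional over $Y$ and does not lie over $\zeta$ has degree zero for both $L$ and $L'$. Hence
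$$M\cdot(L^{n-1}-L'^{n-1})\geqslant\mu_1.\leqno(1.4.2)$$
We claim that
$$\Phi(E)-\Phi(E')\geqslant e+\mu_1+\mu_2.\leqno(1.4.3)$$
If $E'$ is not big or not separable, this follows from $P\geqslant\mu_1$ and $\beta\geqslant\mu_2$. Otherwise $M-M'$ is an effective divisor. Put $\nu=(M-M')\cdot L'^{n-1}$. Then (1.4.2) gives $P-P'\geqslant\mu_1+\nu$.

The fixed divisors for $E'$ are of three kinds. Those lying over $\zeta$ are components of $F$, and contribute at most $e$ to $\beta'$. Those which are also fixed for $E$ contribute at most $\beta-\mu_2$. The others are divisors of $Y$ along which $Y\to Z$ is unramified. They occur in $M-M'$, and contribute at most $\nu$. So $\beta'\leqslant e+\beta-\mu_2+\nu$, and (1.4.3) follows.

Suppose now that $\Phi(E)-\Phi(E')<p$. We check the hypotheses of (1.3). The rank of $O$ over $O_0$ is at most $e$, which gives (a). By purity, the locus where $O$ is not \'etale over $O_0$ is a union of branches of fixed or moving divisors $G$. Make a general linear change of $x_1,\dots,x_n$; this only multiplies $J$ by a constant. Then $x_1,\dots,x_{n-1}$ generate a reduction of $\mathfrak m_\zeta$ on each such $G$, and on the centre of $v$.

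Each branch of $G$ is now finite over $O_1$, of rank at most $e(G)<p$. So $x_n$ satisfies on it a monic equation of degree $<p$ over $O_1$, which gives (b). The map $(x_1,\dots,x_{n-1})$ is quasi-finite at $\zeta$ on the centre of $v$, which gives (c). $\square$

\vskip3mm
\noindent\textit{Proof of (1.2)}. We first recall a bound. Let $H$ be very ample on a projective variety of dimension $n\geqslant1$, let $\Lambda-H$ be nef, and suppose that $E\subset H^0(\Lambda)$ has an image $Z$ of dimension $r<n$. Then
$$\dim E\leqslant\deg Z+r\leqslant\Lambda^r\cdot H^{n-r}+r\leqslant\Lambda^{n-1}\cdot H+n.\leqno(1.4.4)$$

Choose $t_1,\dots,t_s\in K$ lifting a transcendence basis of the residue field of $v$. Choose a normal projective model $X$ on which they define a morphism to $\PP^s$. Let $A$ be the pullback of $\cO(1)$, with $A=0$ if $s=0$, and let $H$ be very ample on $X$. Put
$$\Lambda=mH+NA,\qquad E_0=H^0(X,\Lambda),\qquad E_{i+1}=E_i',\qquad D=\Lambda^n.$$
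We let $N\to\infty$ first, and then $m\to\infty$. Riemann--Roch on the generic fibre $X_\eta$ of $X\to\PP^s$ gives $D/\dim E_0\to n!$. Since $\Lambda$ is very ample and $H\cdot\Lambda^{n-1}\leqslant D/m$, we have
$$\Phi(E_0)=(K_X+(n+1)\Lambda)\cdot\Lambda^{n-1}+2D\leqslant(n+3+O(1/m))\,D.$$
By (1.4.4), at most $D/m+n$ of the nonzero $E_i$ fail to be big.

Next, for $s>0$, we count the indices for which the centre of $v$ has dimension $<s$. View sections as rational functions in the fixed $k(t)$-vector space $H^0(X_\eta,mH)$. As $v$ is trivial on $k(t)$, it takes finitely many values $\gamma$ there. The module $\bigoplus_NH^0(X,mH+NA)$ is finitely generated over the homogeneous coordinate ring of $\PP^s$, and so is its submodule $\{v\geqslant\gamma\}$. Therefore the leading terms of the sections of value $\gamma$ lie in $k[t]_{\leqslant N}\cdot\Sigma_\gamma$, where $\Sigma_\gamma$ is a finite subset of the residue field, independent of $N$.

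Let $\overline E_i$ be the space of leading terms of $E_i$ of minimal value. The centre of $v$ is the image of the rational map defined by $\overline E_i$. If its dimension is $<s$, then (1.4.4), applied to a model of $k(t,\Sigma_\gamma)$, gives $\dim\overline E_i=O_m(N^{s-1})$. Passing from $E_i$ to $E_{i+1}$ lowers the dimension of this graded piece by one. So there are only $O_m(N^{s-1})$ such indices, whereas $\dim E_0$ grows like $N^s$.

Thus, for $(1-o(1))\dim E_0$ indices, $E_i$ is big and the centre of $v$ has dimension $s$. The nonnegative integers $\Phi(E_i)-\Phi(E_{i+1})$ have sum at most $\Phi(E_0)$. For one of these indices the difference is therefore at most $(n+3)\,n!<p$, and (1.4.1) applies. $\square$

\section*{2. Integral cohomology with compact supports}

\textbf{2.0.} We use cdh cohomology for quasi-compact quasi-separated $k$-schemes. A presheaf of complexes is a cdh sheaf when it satisfies Nisnevich descent and sends abstract blow-up squares to homotopy cartesian squares. It is called \textit{finitary} if it commutes with filtered colimits of rings. Cdh sheafification preserves finitary presheaves and their values on henselian valuation rings. These values detect equivalences of finitary cdh sheaves, and schemes of finite type have finite cdh cohomological dimension [E-H-I-K]. Put
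$$\uO^j(X)=R\Gamma_{\cdh}(X,\Omega^j_{-/k}).$$

Valuation rings over $k$, and polynomial rings over them, are \textit{Cartier smooth}: their cotangent complex is a flat module in degree $0$, and the inverse Cartier operator is an isomorphism. This is due to Gabber--Ramero and Gabber; see [K-M].

We also use the following results of [E-M, \S1]. There are finitary Nisnevich sheaves $\ZZ/p(j)^{\mathrm{mot}}$ satisfying the projective bundle formula. Their cdh sheafifications are $\Af^1$-invariant and satisfy the same formula. There is a map from $\ZZ/p(j)^{\mathrm{mot}}$ to syntomic cohomology $\ZZ/p(j)^{\mathrm{syn}}$ whose fibre is a cdh sheaf. Finally, $\ZZ/p(j)^{\mathrm{syn}}(R)[j]$ is the left Kan extension from smooth algebras of
$$\bigl[\,\Omega^j_R\xrightarrow{1-C^{-1}}\Omega^j_R/d\Omega^{j-1}_R\,\bigr],\leqno(2.0.1)$$
and it is equal to this complex when $R$ is Cartier smooth [K-M].

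\stmt{Proposition (2.1)}{Let $R$ be a $k$-algebra.
\begin{enumerate}
\item[(1)] If $R\to R'$ is \'etale, then $\uO^j(R)\otimes_RR'\simeq\uO^j(R')$.
\item[(2)] $\uO^j(R[t])\simeq\uO^j(R)[t]\oplus\uO^{j-1}(R)[t]\,dt$.
\item[(3)] If $R$ is smooth, then $\Omega^j_R\simeq\uO^j(R)$.
\end{enumerate}}

\pf In (1) and (2), both sides extend to finitary cdh sheaves on $R$-algebras. So we may suppose that $R=V$ is a henselian valuation ring of finite rank. Then (1) holds, because the henselian local rings of an \'etale $V$-algebra are valuation rings. Assertion (3) follows from (1) and (2). It remains to prove that $\Omega^j_B\simeq\uO^j(B)$ for $B=V[t]$.

\textit{First step.} Let $G_j$ be the fibre of the map from $\ZZ/p(j)^{\mathrm{mot}}$ to its cdh sheafification. It vanishes on henselian valuation rings, so $G_j(\PP^1_V)=0$ by the projective bundle formula. We show, by induction on the rank of $V$, that all Nisnevich stalks of $G_j$ on $\PP^1_V$ vanish.

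Outside the closed fibre this is the induction hypothesis. At the generic point of the closed fibre the local ring is a valuation ring. So $G_j$ is supported at closed points, and $G_j(\PP^1_V)$ is the direct sum of the remaining stalks. They vanish too, and $G_j(V[t])=0$.

The same argument now applies to $G_j(-\times\Af^1)$, and gives $G_j(V[t,x])=0$.

\textit{Second step.} For a functor $\mathcal F$, let $N\mathcal F(R)$ be the cone of $\mathcal F(R)\to\mathcal F(R[x])$. Let $\delta(\mathcal F)$ be the cone of the map from $\mathcal F(B)$ to the value on $B$ of the cdh sheafification of $\mathcal F$. By the first step, $N\ZZ/p(j)^{\mathrm{mot}}$ vanishes on $B$ and on henselian valuation rings. The fibre of its map to $N\ZZ/p(j)^{\mathrm{syn}}$ is a cdh sheaf. Hence $\delta(N\ZZ/p(j)^{\mathrm{syn}})=0$.

Grade the forms on $R[x]$ by giving $x$ and $dx$ degree $1$. If $R$ is Cartier smooth, the map (2.0.1) for $R[x]$ is injective on the part of positive degree, since $C^{-1}$ is injective and multiplies degrees by $p$. Let $\mathcal N^j(R)$ be the direct summand of its cokernel formed by the degrees $1,p,p^2,\dots$ We obtain $\delta(\mathcal N^j)=0$.

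Write $\mathcal B^j=d\Omega^{j-1}$ and $\mathcal Z^j=\ker(d\,|\,\Omega^j)$. Filter $\mathcal N^j$ by the images of the degrees $\leqslant p^m$. On Cartier smooth rings, the first step of this filtration is
$$(x\,\Omega^j_R\oplus dx\wedge\Omega^{j-1}_R)/d(x\,\Omega^{j-1}_R)\simeq\Omega^j_R.$$
Each later quotient consists of the $j$-forms of degree $p^m$ modulo closed forms, and is isomorphic to $\mathcal B^{j+1}(R)\oplus\mathcal B^j(R)$.

\textit{Third step.} All complexes $\delta$ of presheaves of groups lie in degrees $\geqslant-1$. Suppose that $H^a\delta(\Omega^j)=0$ for all $j$ and all $a<i$. On Cartier smooth rings we have exact sequences
$$0\to\mathcal Z^j\to\Omega^j\to\mathcal B^{j+1}\to0,\qquad0\to\mathcal B^j\to\mathcal Z^j\to\Omega^j\to0.$$
By induction on $a$, they give $H^a\delta(\mathcal Z^j)=H^a\delta(\mathcal B^j)=0$ for all $j$ and all $a<i$. Hence $H^{i-1}\delta(\mathcal N^j/\Omega^j)=0$, and $H^i\delta(\Omega^j)$ injects into $H^i\delta(\mathcal N^j)=0$. By induction on $i$, $\delta(\Omega^j)=0$. $\square$

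\para{2.2.} From now on, schemes are separated and of finite type over $k$. Let $\mathcal F$ be a presheaf of complexes, uniformly bounded below, with descent for \'etale covers and for abstract blow-ups. Write $\mathcal F_X$ for its restriction to the small \'etale site of $X$. We consider two situations.
\begin{enumerate}
\item[(a)] $\mathcal F=\bigoplus_j\uO^j$. By (2.1)(1), $\mathcal F_X$ has quasi-coherent cohomology sheaves. A sheaf is called \textit{small} if it is coherent.
\item[(b)] $\mathcal F$ is arbitrary. A sheaf is called \textit{small} if it is zero.
\end{enumerate}
A complex is small if its cohomology sheaves are small. We say that $X$ is \textit{good at $x$} if $\mathcal F_X$ is small on a neighbourhood of $x$. This is an open condition, and it can be tested on an \'etale neighbourhood. We say that $X$ is \textit{good} if it is good everywhere.

\stmt{Lemma (2.2.1)}{Let $\pi:X'\to X$ be proper and $x\in X$. Suppose that $R\pi_*\mathcal F_{X'}$ is small near $x$, and that $X'$ is good at the points of $\pi^{-1}(x)$ which are not closed in that fibre. Then $X'$ is good at every point of $\pi^{-1}(x)$.}

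\pf The locus $Z$ where $X'$ is not good is closed, and its fibre over $x$ is finite. After shrinking $X$, we may suppose $Z$ finite over $X$ and $R\pi_*\mathcal F_{X'}$ small. On sheaves supported on $Z$, the functor $\pi_*$ is exact and faithful, and its higher derived functors vanish. This settles (b).

In situation (a), each $\mathcal H^q(\mathcal F_{X'})$ has a coherent subsheaf whose quotient $\mathcal M^q$ is supported on $Z$. Modulo coherent sheaves, the Leray spectral sequence reduces to the terms $\pi_*\mathcal M^q$. These are therefore coherent. Now $\mathcal M^q$ is the union of its coherent subsheaves, and by faithfulness this union is stationary. $\square$

\stmt{Proposition (2.3)}{Assume $(R_d)$. In the situation of (2.2), suppose that smooth schemes are good. Suppose also that, for every good $Y$, the direct image on $Y$ of $\mathcal F_{Y\times\PP^1}$ is small. Then every scheme of dimension $\leqslant d$ is good.}

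\pf We use induction on the dimension $n\leqslant d$. Descent for nil-immersions and closed covers reduces us to integral schemes. We prove, by a second induction on $c$, that every integral scheme of dimension $n$ is good at each of its points of codimension $c$. For $c=0$ this is generic smoothness. Let $c\geqslant1$.

\textit{Step 1: birational invariance.} Let $\pi:X'\to X$ be a modification of integral schemes of dimension $n$, and let $x\in X$ have codimension $c$. We claim that $X$ is good at $x$ if and only if $X'$ is good at all points above $x$.

The centre and the exceptional locus of $\pi$ have dimension $<n$. By blow-up descent, the cone of $\mathcal F_X\to R\pi_*\mathcal F_{X'}$ is therefore small. Proper direct images preserve smallness, which gives one implication. The non-closed points of $\pi^{-1}(x)$ have codimension $<c$ in $X'$, so (2.2.1) gives the other.

\textit{Step 2: one valuation.} Let $K$ be a function field of transcendence degree $n$, and $v$ a valuation whose residue field has transcendence degree $\geqslant n-c$. We claim that some proper model of $K$ is good at the centre of $v$, and that this centre has codimension $\leqslant c$. If the transcendence degree is $>n-c$, choose a model on which the centre has codimension $<c$.

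Otherwise write $K^{\sh}=K_1(z)^{\sh}$ as in (1.1). Choose a proper model $Y_1$ of $K_1$ on which the centre $y_1$ has dimension $n-c$. The scheme $Y_1$ has dimension $n-1$, so it is good. In $Y=Y_1\times\PP^1$, the generic point of the fibre over $y_1$ has codimension $c-1$. By (2.2.1), $Y$ is good at the centre of the valuation, which has codimension $c$. By step 1, the same holds for every modification of $Y$.

Let $K''$ be the compositum of $K$ and $K_1(z)$ in $K^{\sh}$. Its valuation ring $V''$ is a localization of an \'etale algebra over the valuation ring of either field. So $V''$ has a centre on a model $Y''$ of $K''$ which is \'etale over a modification of $Y$, and $Y''$ is good there. Likewise, $V''$ is the filtered union of the local rings at its centre of models $X''$ which are \'etale over proper models $X_1$ of $K$.

We can thus choose $X''$ with a birational morphism to $Y''$. By Nagata's theorem, $X''$ is open in a modification of $Y''$. By step 1 it is good at the centre of $V''$. Hence $X_1$ is good at the centre of $v$, which has codimension $c$.

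\textit{Step 3: all valuations.} Let $x\in X$ have codimension $c$. The space of valuations of $k(X)$ with centre $x$ is quasi-compact. By steps 1 and 2, each of them has a good centre on some modification of $X$. Having a good centre on a given modification is an open condition on the valuation. So finitely many modifications suffice; let $X'$ dominate them all.

Every point of $X'$ above $x$ is the centre of one of these valuations. It lies above a good point of codimension $\leqslant c$ of one of the chosen modifications. So it is good, by step 1 or by the induction on $c$. By step 1 again, $X$ is good at $x$. $\square$

\stmt{Theorem (2.4)}{Assume $(R_d)$, and let $\dim X\leqslant d$. The complexes $\uO^j_X$ are bounded, have coherent cohomology, and vanish for large $j$. If $X$ is proper, $\bigoplus_{i,j}H^i_{\cdh}(X,\Omega^j)$ is finite-dimensional over $k$.}

\pf Apply (2.3) in situation (a). Smooth schemes are good by (2.1)(3). By (2.1)(1) and (2), the direct image of $\uO^j_{Y\times\PP^1}$ is $\uO^j_Y\oplus\uO^{j-1}_Y[-1]$. Boundedness follows from the finiteness of the cdh cohomological dimension. A coherent direct sum has only finitely many nonzero terms. $\square$

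\vskip3mm
For any scheme $X$, put
$$C(X)=R\varprojlim_nR\Gamma_{\cdh}(X,W_n\Omega^\bullet).$$
This is a derived $p$-complete complex of $W$-modules with a semilinear Frobenius $\phi$. For a Cartier smooth ring, $W\Omega^\bullet$ has no $p$-torsion, and $W\Omega^\bullet/p^n\to W_n\Omega^\bullet$ is a quasi-isomorphism [B-L-M, 2.7.2 and 9.4.1]. Checking on valuation rings, we get
$$C(X)\otimes^L_Wk\simeq R\Gamma_{\cdh}(X,\Omega^\bullet).\leqno(2.4.1)$$
By (2.1), it follows that $C$ has \'etale descent, and that $C(X)\simeq R\Gamma_{\mathrm{cris}}(X/W)$ for smooth $X$.

\stmt{Proposition - Definition (2.5)}{Let $\overline X$ be a compactification of $X$. The homotopy fibre of $C(\overline X)\to C(\overline X\setminus X)$ does not depend on $\overline X$. We denote it by $R\Gamma_c(X/W)$, and its cohomology by $H^i_c(X/W)$. It is contravariant for proper morphisms. For $Z\subset X$ closed with complement $U$, there is a distinguished triangle
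$$R\Gamma_c(U/W)\to R\Gamma_c(X/W)\to R\Gamma_c(Z/W).$$}

\pf A proper map $\overline X'\to\overline X$ which is an isomorphism over $X$ defines an abstract blow-up square, hence an equivalence of the homotopy fibres. We may therefore suppose $X$ dense in $\overline X$. Such compactifications form a cofiltered system whose transition maps are of this kind. A proper morphism extends to a cartesian square of compactifications, which gives functoriality. The triangle comes from the inclusions $\overline X\setminus X\subset\overline X\setminus U\subset\overline X$, since the middle term is a compactification of $Z$. $\square$

\stmt{Theorem (2.6)}{Assume $(R_d)$, for instance $d\leqslant3$ or $p>(d+3)\,d!$. If $\dim X\leqslant d$, then $R\Gamma_c(X/W)$ is a perfect complex of $W$-modules.}

\pf By (2.5) we may suppose $X$ proper. By (2.4), (2.4.1) and the Hodge spectral sequence, $C(X)\otimes^L_Wk$ has finite-dimensional total cohomology. A derived $p$-complete complex with this property is perfect. $\square$

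\section*{3. Comparison with \'etale cohomology and rigid cohomology}

\stmt{Proposition (3.1)}{For every $X$ and every $p$, there is a distinguished triangle
$$R\Gamma_{\et,c}(X,\ZZ_p)\to R\Gamma_c(X/W)\xrightarrow{1-\phi}R\Gamma_c(X/W).$$}

\pf For $j\geqslant1$, the operator $\phi$ is nilpotent on $W_n\Omega^j$, because $dF=pFd$. So for a $k$-algebra $R$, the fibre of $1-\phi$ on $W_n\Omega^\bullet_R$ is the fibre of $1-\phi$ on $W_n(R)$. By Artin--Schreier--Witt theory, this is $R\Gamma_{\et}(\mathrm{Spec}\,R,\ZZ/p^n)$. \'Etale cohomology with finite coefficients is a cdh sheaf, by proper base change. It is therefore the fibre of $1-\phi$ on $R\Gamma_{\cdh}(-,W_n\Omega^\bullet)$. Pass to the limit over $n$, and apply the result to $\overline X$ and $\overline X\setminus X$. $\square$

\stmt{Theorem (3.2)}{Assume $(R_d)$, for instance $d\leqslant3$ or $p>(d+3)\,d!$. Let $\dim X\leqslant d$.
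\begin{enumerate}
\item[(1)] There is a canonical isomorphism, compatible with Frobenius,
$$R\Gamma_{\mathrm{rig},c}(X)\simeq R\Gamma_c(X/W)\otimes\QQ.$$
\item[(2)] If $k$ is algebraically closed, then for every $i$ the sequence
$$0\to H^i_{\et,c}(X,\ZZ_p)\to H^i_c(X/W)\xrightarrow{1-\phi}H^i_c(X/W)\to0$$
is exact.
\end{enumerate}}

\pf \textit{Assertion (1)}. Let $R\Gamma_{\mathrm{conv}}(Y)$ be convergent cohomology, that is, the rigid cohomology of the pair $(Y,Y)$. It is rigid cohomology when $Y$ is proper. It satisfies descent for \'etale covers [C-T] and for proper surjections [Tsu], hence for abstract blow-ups. It maps naturally to $R\Gamma_{\mathrm{cris}}(Y/W)\otimes\QQ$, and this map is an isomorphism for smooth $Y$ [B], [O]. Crystalline cohomology in turn maps to de Rham--Witt cohomology [Il, II, 1.1], hence to $C(Y)$.

Let $\mathcal F(Y)$ be the cone of the composite $R\Gamma_{\mathrm{conv}}(Y)\to C(Y)\otimes\QQ$. We are in situation (b) of (2.2), and $\mathcal F$ vanishes on smooth schemes. Both theories satisfy the projective bundle formula for $Y\times\PP^1$, given by the product with a generator of $H^2(\PP^1)$. For $C$ this follows from (2.1) and (2.4.1). Hence
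$$\mathcal F(Y\times\PP^1)\simeq\mathcal F(Y)\oplus\mathcal F(Y)[-2].$$
By (2.3), $\mathcal F$ vanishes in dimension $\leqslant d$.

Take a compactification $\overline X$ in which $X$ is dense. Then $R\Gamma_{\mathrm{rig},c}(X)$ is the fibre of $R\Gamma_{\mathrm{rig}}(\overline X)\to R\Gamma_{\mathrm{rig}}(\overline X\setminus X)$, and (1) follows.

\textit{Assertion (2)}. By (2.6), the modules $H^i_c(X/W)$ are finitely generated. Over an algebraically closed field, $1-\phi$ is surjective on any finitely generated $W$-module with a Frobenius-semilinear endomorphism $\phi$. Modulo $p$ this is Lang's theorem, and the general case follows by $p$-adic completeness. The long exact sequence of (3.1) therefore breaks into the stated short exact sequences. $\square$

\vskip3mm
\noindent\textbf{Remark (3.3)}. Tensoring (3.2)(2) with $\QQ$ gives [Et, theo (3.3.13)(2)] for constant coefficients. The bound on $p$ is used only in (1.2). A proof of local uniformization in dimension $\leqslant d$, or only of $(R_d)$, would extend (2.4), (2.6) and (3.2) to all primes in that range of dimensions.

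\section*{References}

\begin{description}
\item[{[Ab]}] S. Abhyankar, \textit{Resolution of singularities of embedded algebraic surfaces}, Academic Press, 1966.
\item[{[B]}] P. Berthelot, \textit{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997).
\item[{[B-L-M]}] B. Bhatt, J. Lurie, A. Mathew, \textit{Revisiting the de Rham--Witt complex}, Ast\'erisque 424 (2021).
\item[{[C-P]}] V. Cossart, O. Piltant, \textit{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008), 321 (2009).
\item[{[C-T]}] B. Chiarellotto, N. Tsuzuki, \textit{Cohomological descent of rigid cohomology for \'etale coverings}, Rend. Sem. Mat. Univ. Padova 109 (2003).
\item[{[E-H-I-K]}] E. Elmanto, M. Hoyois, R. Iwasa, S. Kelly, \textit{Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. 379 (2021).
\item[{[E-M]}] E. Elmanto, M. Morrow, \textit{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.
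\item[{[E-S]}] V. Ertl, A. Shiho, \textit{On infiniteness of integral overconvergent de Rham--Witt cohomology modulo torsion}, Tohoku Math. J. 72 (2020).
\item[{[E-S-S]}] V. Ertl, A. Shiho, J. Sprang, \textit{Integral $p$-adic cohomology theories for open and singular varieties}, arXiv:2105.11009.
\item[{[Et]}] J.-Y. Etesse, \textit{Cohomologie syntomique: liens avec les cohomologies \'etale et rigide}, arXiv preprint, 2009.
\item[{[H-K-K]}] A. Huber, S. Kebekus, S. Kelly, \textit{Differential forms in positive characteristic avoiding resolution of singularities}, arXiv:1407.5786.
\item[{[Il]}] L. Illusie, \textit{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'ENS 12 (1979).
\item[{[JS]}] \textit{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.
\item[{[K-M]}] S. Kelly, M. Morrow, \textit{$K$-theory of valuation rings}, Compositio Math. 157 (2021).
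\item[{[Me]}] A. Merici, \textit{A motivic integral $p$-adic cohomology}, arXiv preprint.
\item[{[M-R-S]}] A. Merici, K. R\"ulling, S. Saito, \textit{A construction of tame sheaves and tame de Rham--Witt cohomology}, arXiv:2605.20858.
\item[{[O]}] A. Ogus, \textit{The convergent topos in characteristic $p$}, The Grothendieck Festschrift III, Birkh\"auser, 1990.
\item[{[SGA 4]}] M. Artin, A. Grothendieck, J.-L. Verdier, \textit{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Lecture Notes in Math. 269, 270, 305.
\item[{[Tsu]}] N. Tsuzuki, \textit{Cohomological descent of rigid cohomology for proper coverings}, Invent. Math. 151 (2003).
\end{description}

\end{document}
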